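\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sp}{\mathrm{Sp}}
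\newcommand{\Per}{\mathrm{Per}}
\newcommand{\res}{\mathrm{res}}

\begin{document}
\title[Stability conditions and the Siegel space]{Bridgeland stability conditions on products with powers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a smooth complex projective variety and $E$ a very general elliptic curve. We prove that the distinguished component of the space of stability conditions on $B\times E^n$ is a space of linear maps from the closed Siegel domain to the space of stability conditions on $B$. This determines all numerical stability conditions on products of powers of very general elliptic curves. Their double quotient contains a product of Siegel modular varieties, on which the Weil--Petersson metric is the Bergman metric.
\end{abstract}

\maketitle

\section{Introduction}

This article describes the stability conditions on $B\times E^n$, for a smooth projective variety $B$ and an elliptic curve $E$, in terms of those on $B$ and of the Siegel upper half-space $\HH_n$.

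Our starting point is a theorem of Fan, Kanazawa and Yau \cite{FKY}. For generic $E$, they showed that the stability conditions on $E^2$ with isotropic central charge form the Siegel modular variety $\Sp(4,\Z)\backslash\HH_2$, modulo autoequivalences and the action of $\C$. They identified their Weil--Petersson metric on it with the Bergman metric, and they expected an analogue for $E^n$.

For $n\ge3$ the Siegel space can only be a small part of the answer, since $\dim\Stab(E^n)$ is a Catalan number. Kontsevich conjectured a description of $\Stab(E^n)$ by forms that vanish on no Lagrangian subspace; see Haiden \cite{Hai}. The cases $n\le2$ are due to Bridgeland \cite{Bri,Bri2}, and Haiden and Sung \cite{HS} determined a component for $n=3$. For general $B$, Liu \cite{Liu} constructed stability conditions on products with curves, and \cite{Arr} lifts continuous families to such products. Li, Macr\`i, Perry, Stellari and Zhao \cite{LMP}, following \cite{FLZ}, showed that a stability condition on $B\times E$ is determined by its central charge and its restrictions to fibres. We determine which data occur, for every $B$ and $n$.

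Let $\Stab^\dagger(B)$ be the component containing the stability conditions constructed in \cite{Li,LLL}. Let $\overline{\HH}_n$ be the closure of the set of classes $e^{-\omega}$, $\omega\in\HH_n$, in the projectivized complex numerical Grothendieck group of $E^n$.

\begin{Thm}[Theorem \ref{main}]\label{A}
Assume that $j(E)$ is transcendental over a finitely generated field of definition of $B$. Then $\Stab(B\times E^n)$ has a connected component $\Stab^\dagger(B\times E^n)$ whose quotient by $\C$ is the space of all continuous maps
$$
\overline{\HH}_n\longrightarrow\Stab^\dagger(B)/\C
$$
with central charge of the form $\xi\mapsto Z(-\otimes\xi)$, for a bilinear $Z$. If $\Stab(B)$ is connected, then so is $\Stab(B\times E^n)$.
\end{Thm}

In particular, every point of $\Stab^\dagger(B)$ has a product with every numerical stability condition on $E^n$. When $B$ is a point, Theorem \ref{A} is Kontsevich's conjecture for transcendental $j(E)$. Since $B$ is arbitrary, the theorem can be iterated. This gives the following extension of \cite{FKY}.

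\begin{Thm}[Theorem \ref{products}, Corollary \ref{WP}]
Let $A=E_1^{n_1}\times\dots\times E_r^{n_r}$, with algebraically independent $j(E_i)$. Let $U$ be the set of central charges, up to scale, that have no zero on $\prod\overline{\HH}_{n_i}$. Then
$$
\Aut(\DD_A)\backslash\Stab(A)/\C\ \cong\ \Big(\prod\Sp(2n_i,\Z)\Big)\backslash U .
$$
The Pl\"ucker quadrics cut out $\prod\Sp(2n_i,\Z)\backslash\HH_{n_i}$ in this space, and on this locus the Weil--Petersson metric is the product of the Bergman metrics.
\end{Thm}

Some independence between $B$ and $E$ is necessary, since for $B=E$ the numerical Grothendieck group of the product is too large. Our proof needs a degeneration of $E$ which fixes $B$, so it does not cover algebraic values of $j(E)$.

The difficulty is to keep the support property along a path of central charges. We degenerate $E$ and deform a stability condition on a category of torsion objects on finer and finer models. The thin slices of such an object behave like products of objects on $B$ with Lagrangian planes, and this gives the estimate we need. Several ideas are borrowed. The view of models as metrics, or as Lagrangian representatives, is that of \cite{HKKP}; see also \cite{LiY}. Testing against quadratic functions is modelled on viscosity solutions \cite{HL}. Averaging barcodes over a family of test objects is the tomograph method of \cite{CGG}. The regularity argument in Lemma \ref{rect} adapts the one for transport rays \cite{EG}.

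\subsection*{Structure of article}
Section \ref{S2} constructs the restriction map and introduces stability conditions with continuous Harder--Narasimhan filtrations. Section \ref{S3} builds the category attached to the degeneration. Section \ref{S4} proves the support estimate and Theorem \ref{A}. Section \ref{S5} treats abelian varieties and the Weil--Petersson metric.

\subsection*{Notation and conventions}
We write $\DD_X=\mathrm{D^bCoh}(X)$, and $\NN(X)$ for its numerical Grothendieck group. $\Stab(X)$ is the space of stability conditions with the support property on $\NN(X)$. We fix a polarization of $B$. The distinguished stability conditions of \cite{LLL} satisfy a mass--Hom bound, so they lie in $\Stab(B)$; this defines $\Stab^\dagger(B)$. An element $z\in\C$ multiplies central charges by $e^{\ii\pi z}$ and adds $\Re z$ to phases. Functors are derived, and categories carry their natural enhancements. The letter $C$ denotes constants that may change from line to line.


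\section{Bridgeland stability conditions}\label{S2}

\subsection{Linear families}
Let $B$ be defined over a countable algebraically closed field $k\subset\C$, let $j(E)\notin k$, and put $A=E^n$. We identify $\mathrm{NS}(A)_\R$ with the real symmetric matrices, or quadratic forms, so that $\int_Ae^Q=\det Q$. The classes $e^Q$ span $\NN(A)_\R$. This space is the primitive part of $\bigwedge^n\R^{2n}$, the class $e^Q$ is the Pl\"ucker vector of the graph of $Q$, and $\Aut(\DD_A)$ acts on it as $\Sp(2n,\Z)$ up to sign \cite{Orl}, \cite[Sections 2--3]{HS}.

An algebraic class on $B\times A$ is fixed by a subgroup of finite index in the monodromy group $\mathrm{SL}(2,\Z)$ of $E$, which acts trivially on $H^*(B)$. The invariants in $H^*(A)$ are spanned by the $e^Q$. Hence $\NN(B\times A)_\R=\NN(B)_\R\otimes\NN(A)_\R$. We fix a norm on its complexification.

Let $\LL$ be the closure of $\{ce^{-\omega}: c\in\C^\times,\ \omega\in\HH_n\}$ in $\NN(A)_\C\setminus0$. It is a $\C^\times$-bundle over $\overline{\HH}_n$, which the Cayley transform identifies with the symmetric matrices of norm at most $1$. Its universal cover $\widetilde\LL$ carries an action of $\C$, and we write $\xi[m]$ for the action of $m\in\Z$. We fix a lift to $\widetilde\LL$ of the closed tube $\{e^\zeta:\Im\zeta\le0\}$.

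\begin{Def}
A linear family is a continuous $\C$-equivariant map $\varsigma:\widetilde\LL\to\Stab(B)$ such that $\varsigma_\xi$ has central charge $Z(-\otimes\xi)$ for some $Z:\NN(B)\otimes\NN(A)\to\C$. We write $\varsigma_\zeta$ for its value at $e^\zeta$, and put
$$
\kappa(\varsigma)=\sup\Big\{\frac{\|[\EE]\otimes\xi\|}{|Z([\EE]\otimes\xi)|}\ :\ \xi\in\widetilde\LL,\ \EE\text{ is $\varsigma_\xi$-semistable}\Big\}.
$$
We denote by $\Lin(B)$ the set of linear families, and by $\Lin^\dagger(B)$ the subset of those with values in $\Stab^\dagger(B)$.
\end{Def}

Since $\overline{\HH}_n$ is compact, Bridgeland's deformation theorem shows that $\Lin(B)$ is a complex manifold with local coordinate $Z$, and that $\kappa$ is locally bounded. Multiplying the Cayley coordinate by $t\in[0,1]$ is induced by a linear operator on $\NN(A)_\C$, which multiplies the minors of size $j$ by $t^j$. As in \cite{Hai}, composition with these operators retracts $\Lin(B)$ onto a copy of $\Stab(B)$. Thus $\Lin^\dagger(B)$ is connected.

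We recall three facts about $\sigma\in\Stab(X\times E)$, for smooth projective $X$.
\begin{enumerate}
\item[(F1)] It is invariant under $E\times\mathrm{Pic}^0(E)$ \cite[Theorem 3.5.1]{Pol}.
\item[(F2)] Calling $F$ semistable when $F\boxtimes\OO_0$ is semistable defines a point of $\Stab(X)$ \cite[Lemma 5.16]{OY}. This point and the central charge determine $\sigma$ \cite[Section 3]{LMP}.
\item[(F3)] If $F\in\PP(\phi)$, then $F\otimes\OO_{X\times0}\in\PP[\phi,\phi+1]$ \cite[Lemma 2.3]{Li}.
\end{enumerate}
The uniqueness in \cite{LMP} is stated for the categories of objects supported on fibres. It gives (F2) because, by Nakayama's lemma, such an object lies in $\PP(>\phi)$ exactly when its restriction to the fibre does.

\begin{Prop}\label{restrict}
There is an open embedding $\res:\Stab(B\times A)\to\Lin(B)$ which preserves $Z$ and has the following property. If $L$ is a semihomogeneous bundle of slope $Q$, then $\EE$ is $\res(\sigma)_Q$-semistable of phase $\phi$ if and only if $\EE\boxtimes L$ is $\sigma$-semistable of phase $\phi$.
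\end{Prop}

\begin{proof}
The group $\Sp(2n,\Z)$ is transitive on rational Lagrangians, so a simple semihomogeneous bundle is the image of a skyscraper sheaf under an autoequivalence. Hence (F1) and (F2) define $\varsigma_Q$ for rational $Q$, with locally uniform support constants.

Let $Q'-Q$ be rational, semipositive and of rank one, and let $\PP,\PP'$ be the slicings of $\varsigma_Q,\varsigma_{Q'}$. The bundles can be chosen with $\Hom(L,L')\ne0$ and $\Hom(L',L[1])\ne0$. This gives $\PP(\phi)\subset\PP'[\phi,\phi+1]$ and $\PP'(\phi)\subset\PP[\phi-1,\phi]$. Let $F$ be the first $\PP'$-factor of $\EE\in\PP(\phi)$, of phase $\phi+e$ with $e>0$. The triangle $F\to\EE\to F'$ shows that $F\in\PP[\phi+e-1,\phi]$. So the two central charges of $F$ make an angle of at least $\pi e$, and $e\le C|Q-Q'|$. Therefore $\varsigma_Q$ extends continuously to real $Q$.

Let $X$ be multiplication by a semipositive class of rank one, so that $X^2=0$. By (F3) and density, $q(v)=\Im\big(Z(Xv)\overline{Z(v)}\big)$ is nonnegative on semistable classes. On the kernel of $Z\circ e^{-\ii sX}$ we have $q=-s|Z(Xv)|^2$. If $q_0$ is a quadratic form giving the support property, then $q_0+Cq$ is negative definite on these kernels for $s$ in any given interval $[0,s_1]$, once $C$ is large. By \cite[Theorem 1.2]{Bay}, the path $Z\circ e^{-\ii sX}$, $s\ge0$, lifts to $\Stab(B\times A)$. Repeating this, we lift $Z\circ e^{-\ii Q'}$ continuously for all $Q'\ge0$. Restricting these lifts defines $\varsigma_\zeta$ on the closed tube.

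The $\Sp(2n,\Z)$-translates of the tube form an open cover of $\overline{\HH}_n$, and the construction applies on each of them. The overlaps are connected and contain rational real points, where the results agree modulo $\C$. So they glue to a map $\overline{\HH}_n\to\Stab(B)/\C$, which lifts to a linear family. The map $\res$ is continuous and preserves the local coordinate $Z$. It is injective by (F2).
\end{proof}

\subsection{Continuous stability conditions}

\begin{Def}
A continuous stability condition with central charge $Z$ is a decreasing family of bounded t-structures $(\PP(>\phi),\PP(\le\phi))$, with $\PP(>\phi+1)=\PP(>\phi)[1]$, such that the following holds. For each $T\ne0$ there is a nonzero finite measure $\mu_T$ on $\R$, with compact support, such that the truncations of $T$ satisfy
$$
Z(T^{(a,b]})=\int_{(a,b]}e^{\ii\pi\phi}\,d\mu_T(\phi).
$$
We put $m(T)=\mu_T(\R)$ and $g_T(\theta)=\Im\big(e^{-\ii\pi\theta}Z(T^{(\theta,\theta+1]})\big)$.
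\end{Def}

By the long exact cohomology sequence, $g_T(\theta)$ is subadditive in exact triangles. So is $m(T)=\frac\pi2\int g_T$. The function $g_T$ is the convolution of $\mu_T$ with a fixed compactly supported function, so it determines $\mu_T$.

Let categories with continuous stability conditions be indexed by a countable set with a nonprincipal ultrafilter. Take the sequences $T=(T_i)$ for which the $\mu_{T_i}$ have bounded mass and support, with the ultraproducts of the Hom groups as morphisms. The \emph{ultraproduct} is the Verdier quotient by the \emph{null} sequences, those with $\lim m(T_i)=0$.

\begin{Lem}\label{ultra}
The ultraproduct has a continuous stability condition with $\mu_T=\lim\mu_{T_i}$.
\end{Lem}

\begin{proof}
By subadditivity, $g_T$ and hence $\mu_T$ are invariant under isomorphisms in the quotient. Let $\PP(I)$ consist of the objects whose measure is concentrated on $I$. If $\phi_i$ decreases to $\phi$ slowly enough, the truncations of $T_i$ at $\phi_i$ give a triangle with ends in $\PP(>\phi)$ and $\PP(\le\phi)$. A morphism from $\PP(>\phi)$ to $\PP(\le\phi)$ is represented by a morphism of sequences $T\to T'$. For slow $\phi_i$, the maps $T_i^{>\phi_i}\to T_i$ and $T'_i\to T_i'^{\le\phi_i}$ become isomorphisms. So the morphism is zero.
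\end{proof}

\begin{Lem}\label{six}
Let $T\mapsto T'$ be an autoequivalence that preserves a continuous stability condition, and let $f:T'\to T$ be a natural transformation, with cone $T/f$. Let $T\in\PP(\frac14,\frac34]$, and take images and cokernels in $\PP(0,1]$. Then $\operatorname{im}f\in\PP(\frac14,\frac34]$ and
$$
m(T/f)\le6\,\Im Z(\operatorname{coker}f).
$$
If $T$ is a subquotient of $P^{(0,1]}$, then $m(T/f)\le6\,m(P/f)$.
\end{Lem}

\begin{proof}
The image is a subobject of $T$ and a quotient of $T'$. The kernel lies in $\PP(0,\frac34]$, where $\cos\pi\phi+3\sin\pi\phi\ge1$. The cokernel lies in $\PP(\frac14,1]$, where $-\cos\pi\phi+3\sin\pi\phi\ge1$. They have the same central charge, and adding the two estimates gives the inequality. The number $\Im Z(\ker f)=\Im Z(\operatorname{coker}f)$ does not increase on passing to a subobject or a quotient. For $P^{(0,1]}$ it is at most $g_{P/f}(0)$.
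\end{proof}


\section{Degeneration}\label{S3}

\subsection{Mumford models}
We now work over $k$. Call the linear forms $x_i$ and $x_i-x_j$ \emph{roots}. The hyperplanes on which a root is an integer cut out a unimodular triangulation of $\R^n$. The cone over it defines a smooth toric scheme $Y$, whose torus $\mathbb T$ has coordinates $(z,t)$. The divisor $Y_0=\{t=0\}$ is reduced with normal crossings, and has projective components $Y_a$, $a\in\Z^n$. For a function $u$ on $\R^n$ put
$$
\OO(u)=\OO\Big(\sum_a\lfloor u(a)\rfloor Y_a\Big).
$$
The group $\Z^n$ acts by $z\mapsto t^az$. By \cite{Mum}, the formal quotient $\widehat Y/N\Z^n$ comes from a regular projective scheme $X_N$ over $k[[t]]$.

The map $\delta_N(z,t)=(z^N,t^{N^2})$ extends to $Y$. Let
$$
\XX_N=\big[\widehat Y/(N\Z^n\ltimes\ker\delta_N)\big],
$$
regarded as the quotient of $X_{N^2}$ by a finite group. It is a regular proper stack over $k[[q]]$, where $q=t^{N^2}$. Its generic fibre is the $n$-th power of the Tate curve, which we again call $A$. The map $\delta_r$ induces a birational morphism $\pi:\XX_{Nr}\to\XX_N$ with $\pi_*\OO=\OO$.

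Let $\TT_N\subset\DD_{B\times\XX_N}$ consist of the objects supported on the special fibre. For $\epsilon\ge0$ we write $q^\epsilon$ for the canonical section of $\OO(\epsilon N^2)$. It maps a twist of $T$ to $T$, with cone $T/q^\epsilon$. We suppress these twists from the notation, so that $t=q^{1/N^2}$.

Objects $T,T'$ are \emph{$\epsilon$-interleaved} if there are maps between them, twisted by $\epsilon$, whose two composites are $q^{2\epsilon}$. A map whose cone is killed by $q^\epsilon$ gives a $2\epsilon$-interleaving. Conversely, the cone of an $\epsilon$-interleaving is killed by $q^{4\epsilon}$. An object killed by $q^\epsilon$ is a summand of its reduction modulo $q^\epsilon$. Hence, for a shift-invariant function $h\ge0$ that is additive on sums and subadditive in triangles,
\begin{equation}\label{inter}
h(\mathrm{cone})\le h(T/q^{4\epsilon})+h(T'/q^{4\epsilon}).
\end{equation}

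Let $\TT_c$ be the category of $\mathbb T$-equivariant complexes on $B\times Y$ with proper support. With $p$ the projection to $B$, put
$$
W^c_u(P)=p_*(P\otimes\OO(u))^{\mathbb T}\in\DD_B .
$$
The discrete Heisenberg group $\Gamma$ acts on functions by integral translations and by adding integral affine functions. It acts on $\TT_c$ so that $W^c_u(gP)=W^c_{g^{-1}u}(P)$. It is a lattice in the group $J^1\R^n$ of $1$-jets $(x,p,s)$. Let $\Gamma_N$ be its image under the dilation $(x,p,s)\mapsto(Nx,Np,N^2s)$. Objects of $\TT_N$ are the same as $\Gamma_N$-equivariant, locally finite ind-objects of $\TT_c$. So we have induction functors
$$
\TT_c\to\TT_N,\qquad \rho_D:\TT_{DN}\to\TT_N .
$$
The restriction $\rho_D^*$ is a left and right adjoint of $\rho_D$. Both are given by a finite \'etale correspondence, and they commute with $\pi^*$ and $\pi_*$. For example, $\rho_N:\TT_N\to\TT_1$ is pullback to $X_N$ followed by pushforward to $X_1$.

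Let $u$ be the sum of a rational quadratic polynomial and a smooth periodic function, and let $u_N(x)=N^2u(x/N)$. Inducing $\OO(u_N)$ from the stabilizer of $u_N$ in $\Gamma_N$ gives a vector bundle $L_u$ on $\XX_N$. Its generic fibre is semihomogeneous, of slope $Q$ if $u$ has quadratic part $Q/2$. Put
$$
W_u(T)=p_*(T\otimes L_u)\in\DD_B .
$$
If $T$ is induced from $P$, this is the sum of the $W^c_{u'}(P)$ over the $\Gamma_N$-orbit of $u_N$. Comparing piecewise linear interpolations shows that
\begin{equation}\label{Lu}
\pi^*L_u\text{ and }L_u\text{ are $C/N^2$-interleaved on }\XX_{Nr},
\end{equation}
where $C$ depends only on a bound for the Hessian of $u$.

Fix a very ample bundle $\OO(1)=H\boxtimes L_{Q_0/2}$, embedding $B\times X_1$ in $\mathbb P^d$. Fix even integral forms $Q_j$, including $0,Q_0,\dots,nQ_0$, such that the $e^{Q_j}$ are a basis of $\NN(A)_\R$. For $\EE\in\DD_B$ and $T\in\TT_N$ put
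$$
|\EE|=\sum_{a=1}^{d+1}\dim H^*(\EE\otimes H^{-a}),\qquad
M(T)=N^{-n-2}\sum_{a=1}^{d+1}\dim H^*(\rho_NT\otimes\OO(-a)).
$$
Define $v(T)\in\NN(B)_\R\otimes\NN(A)_\R$ by
$$
\int_Av(T)\,e^{Q_j}=N^{-n-2}\,[W_{Q_j/2}(\rho_NT)].
$$
The bundles $\OO(-a)$ generate the derived category, so $\|v\|\le CM$. All central charges below factor through $v$.

\begin{Prop}\label{initial}
There are stability conditions $\sigma_0$ on all the $\TT_N$, with a common central charge, such that $C^{-1}M\le m\le CM$ uniformly in $N$. The twists and the functors $\rho_D,\rho_D^*$ preserve semistability and phases. There is $\sigma_B\in\Stab^\dagger(B)$ such that $\EE\boxtimes\OO_x\in\TT_1$ is semistable of phase $\phi$ whenever $\EE$ is, for each closed point $x$.
\end{Prop}

\begin{proof}
We use \cite[Theorems 1.1 and 1.3]{LLL} and the construction behind them. There is a stability condition on $\mathbb P^d$ over $k[[t]]$ that pulls back, along the closed embeddings, to stability conditions on $B\times X_1$ and on $B$ over $k[[t]]$. They satisfy openness, semistable reduction and, on the fibres, a mass--Hom bound. By \cite[Section 13]{BLM} we obtain a stability condition on $\TT_1$, whose stable objects come from the special fibre. Its central charge depends only on the Hilbert polynomial, so it factors through $v$. The mass--Hom bound gives $M\le Cm$, and Beilinson's resolution gives $m\le CM$.

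Consider an irreducible algebraic family of conservative functors $F_s$ to $\DD_{\mathbb P^d}$. If two members pull the slicing back to slicings, then these agree. Indeed, by openness a general $F_s$ maps both Harder--Narasimhan filtrations of a given object $T$ to that of $F_sT$.

Apply this on the special fibre to the twists by the flat line bundles in $\Hom(\Z^n,k^\times)$. They preserve $\sigma_0$, so $\sigma_0$ lifts to every $X_N$ \cite{Pol,MMS}. Apply it next to the finite maps to $\mathbb P^d$ given by base-point-free tuples of sections of $\OO(1)$ on the special fibre of $B\times X_{N^2}$. It shows that the lift is invariant under the finite group defining $\XX_N$, so it descends. The resulting slicings are compatible with pullback and pushforward along the \'etale maps between these stacks.
\end{proof}

Any two bounded t-structures on $\mathbb P^d$ are at finite distance. So a family of objects has bounded $\sigma_0$-phases if and only if it lies in a bounded range of cohomological degrees. We then say that it has bounded \emph{amplitude}.

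\subsection{Cells}
Resolve $\OO_{Y_0}$ by the structure sheaves of the toric strata. Resolve the diagonal of each stratum, equivariantly, by sums of exterior products of line bundles; this is possible by the syzygy theorem for the Cox ring. Up to $\Gamma$, only finitely many line bundles $S$ on strata occur. A \emph{cell} is an object of $\TT_N$ induced from some $\EE\boxtimes gS$. It has \emph{weight} $|\EE|$ and \emph{position} $g\in\Gamma_N\backslash\Gamma$. Cells whose distance in the word metric exceeds a constant $c_0$ have no morphisms in any degree.

The resolutions give the following, for every $G\in\TT_N$.
\begin{equation}\label{cells}
\parbox{0.85\textwidth}{The object $G/t$ has a filtration of bounded length whose factors are direct sums of cells, of total weight at most $CN^{n+2}M(G/t)$.}
\end{equation}
Indeed, the total weight is a finite sum of terms $|p_*(\rho_NG\otimes S)|$, and $t$ kills $S$. A $\sigma_0$-stable object is killed by $t$, so it is a summand of its reduction. Hence, for $h$ as in \eqref{inter},
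\begin{equation}\label{max}
\text{if $h\le cN^{-n-2}\cdot\text{weight}$ on cells, then $h\le CcM$ on $\TT_N$.}
\end{equation}

Let $\FF$ be the space of real trigonometric polynomials on $\R^n/\Z^n$ of degree at most two in each variable, with a Lebesgue measure $df$. Its elements have arbitrary $2$-jets at each point.

\begin{Lem}\label{tomo}
Let $T\in\TT_N$.
\begin{enumerate}
\item If $Q$ is even and integral, and $f$ ranges over a fixed bounded subset of $\FF$, then $\int|W_{Q/2+f}(T)|\,df\le CM(T)$.
\item We have $M(\pi^*T)\le CM(T)$ and $M(\pi^*T/q^\epsilon)\le CN^2\epsilon M(T)$, uniformly in $r$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{max} we only need to treat cells.

(1) If $u$ has bounded second differences, then $W^c_u(gS)$ has bounded dimension, and it vanishes unless the $1$-jet of $g^{-1}u$ at $0$ is bounded. For $u=(Q/2+f)_N$ and $g$ in a given coset of $\Gamma_N$, this confines $f$ to a set of measure $O(N^{-n-2})$.

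(2) Applying $\rho_N$, we may assume that $N=1$, and we may omit $B$. The first bound follows from the second. Since $S$ is built from negative powers $L$ of $L_{Q_0/2}$, it suffices to prove that $M(\pi^*L/t)=O(r^{-2})$ on $\XX_r$. By Kodaira vanishing on the strata, an anti-ample line bundle on the special fibre of $X_r$ has cohomology only in degree $n$. So the dimensions in question are, up to sign, Euler characteristics on the generic fibre, and these are $O(r^n)$.
\end{proof}

\begin{Prop}\label{approx}
Let $T\in\TT_{Nr}$. The following hold with constants that depend only on the amplitude of $T$.
\begin{enumerate}
\item $T$ is killed by $q^{C(N^{-2}+N^nM(T))}$.
\item There is $G\in\TT_N$ of bounded amplitude such that $\pi^*G$ and $T$ are $C/N^2$-interleaved, and $M(G/t)\le CM(T/q^{1/N^2})$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $t=q^{1/N^2}$. The relative dualizing sheaf $\omega_\pi$ is $\OO((r^2-1)Y_0)$. The unit of $\pi_*\dashv\pi^!$ and the counit of $\pi^*\dashv\pi_*$ give
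$$
T\longrightarrow\pi^*\pi_*T\otimes\omega_\pi\longrightarrow T\otimes\omega_\pi .
$$
The composite comes from a map of kernels $\Delta_*\OO\to\Delta_*\omega_\pi$. These sheaves have no $q$-torsion, so the map is determined on the generic fibre, and it is the canonical section. Thus $t$ kills every object with zero pushforward. In particular $\pi^*\pi_*T$ and $T$ are $2/N^2$-interleaved.

Put $T_1=\rho_N\pi_*T\in\TT_1$ and $\nu=N^{n+2}M(T/t)$. Apply Lemma \ref{tomo}(1) to $\rho_NT$ and to $\rho_NT/q$, with $Q=-aQ_0$, and choose a good $f$. We find that $t^C$ on $H^*(T_1\otimes\OO(-a))$ factors through a module with length at most $CN^{n+2}M(T)$ and with at most $C\nu$ generators. Beilinson's resolution now gives (1).

It also shows that, on $\mathbb P^d$, the object $T_1$ is $C$-interleaved with an object $P$ such that $m(P/t)\le C\nu$. To obtain $P$, replace each module $V$ in the resolution by $t^CV$, pulling back and pushing out the extension classes.

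Cut $\pi_*T$ into boundedly many truncations $U_j$, each in an interval of phases of length $\frac12$. Let $t^CU_j$ be the image in the heart centred at this interval. On $\mathbb P^d$ it becomes a subquotient of a cohomology object of $P$. By Lemma \ref{six}, $M(t^CU_j/t)\le CM(T/t)$. Pulling back and pushing out once more, we assemble the $t^CU_j$ into $G$.
\end{proof}

\subsection{The limit category}
A \emph{scale} consists of a nonprincipal ultrafilter on a countable set and integers $N_i$, such that each positive integer divides almost all $N_i$. Let $\RR$ be the full subcategory of the ultraproduct of the $(\TT_{N_i},\sigma_0)$ defined by
$$
\lim_{\epsilon\to0}M(T/q^\epsilon)=0 .
$$
By Lemmas \ref{ultra} and \ref{six}, $\sigma_0$ induces a continuous stability condition on $\RR$. Rounding the exponents of $q$ has no effect in $\RR$. Put $\Per(T)=\sup_\epsilon M(T/q^\epsilon)/\epsilon$.

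Let $\Bbbk$ be the ultrapower of $k$, and let $\TT_N^\Bbbk$ be the category $\TT_N$ over $\Bbbk$. A sequence in $\TT_N$ of bounded mass and amplitude consists of summands of objects built from boundedly many cells. Such sequences are therefore the objects of $\TT^\Bbbk_N$, and Hom groups over $\Bbbk$ are ultraproducts. By Lemma \ref{tomo}(2), pullback defines $\iota:\TT_N^\Bbbk\to\RR$. Proposition \ref{approx} gives three facts, with constants depending on the amplitude.
\begin{enumerate}
\item[(R1)] Every $T\in\RR$ is killed by $q^{C(1+M(T))}$. Null sequences are killed by $q^\epsilon$ for every $\epsilon>0$.
\item[(R2)] Consequently, $t^2$ kills the kernel and cokernel of $\iota$ on Hom groups.
\item[(R3)] Every $T\in\RR$ has an \emph{approximant} $G\in\TT_N^\Bbbk$: the objects $\iota G$ and $T$ are $C/N^2$-interleaved, and $M(G/t)\le C\Per(T)/N^2$.
\end{enumerate}

Call a continuous stability condition on $\RR$ \emph{admissible} if it is invariant under twists, lies at finite distance from $\sigma_0$, and has mass comparable to $M$. Rotating an admissible stability condition gives another one.

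\begin{Prop}\label{deform}
Let $\sigma$ be admissible. If $\Im Z'=\Im Z$ and $|Z'-Z|\le m/10$, then there is an admissible $\sigma'$ with central charge $Z'$ and the same heart $\PP(0,1]$. Its distance from $\sigma$ is at most $1/10$.
\end{Prop}

\begin{proof}
We use Harder--Narasimhan polygons, as in \cite{Bay}. For $T$ in the heart let $a(T)=\sup_{X\subset T}(-\Re Z(X))$, and put
$$
\ell(T)=\Im Z(T)+2a(T)+\Re Z(T)=\int\big(|\cos\pi\phi|+|\sin\pi\phi|\big)\,d\mu_T .
$$
Define $a'$ and $\ell'$ by the first expression, with $Z'$ in place of $Z$. For $X\subset T$ we have $m(X)\le\Im Z(T)+2a(T)+\Re Z(X)$. It follows that $|a'-a|\le\ell/10$ and $|\ell'-\ell|\le3\ell/10$.

Fix $\phi\in(0,1)$ and let $\lambda=\Im(e^{-\ii\pi\phi}Z')$. Choose $X_j\subset T$ such that $\lambda(X_j)$ tends to its supremum and $\Im Z(X_j)$ tends to the smallest possible limit. The sums and intersections of pairs $X_j,X_{j'}$ are also maximizing. So, on $X_j/(X_j\cap X_{j'})$, the numbers $\Im Z$, $\lambda$ and the supremum of $\lambda$ over subobjects all tend to zero. Hence so does the mass.

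Represent the triangles $X_j\to T\to T/X_j$ and the comparison maps by sequences of a fixed amplitude, and take a slowly increasing diagonal. We get a triangle $X\to T\to X'$, whose ends are joined to $X_j$ and $T/X_j$ by maps with cones of mass tending to zero. So $X$ and $X'$ belong to $\RR$ and to $\PP[0,1]$. Then $X^{(0,1]}$ is a subobject of $T$ which attains both limits. It is the smallest maximizer of $\lambda$.

These maximizers define nested torsion pairs, and hence t-structures. Their central charges are the extreme points of a convex arc from $0$ to $Z'(T)$, whose $\ell^1$-length is $\ell'(T)$. Let $\mu'_T$ be the distribution of its directions with respect to arc length. The arc has no segment of phase $0$. Indeed, for each $\delta>0$, every quotient $T''$ of $T$ satisfies
$$
\Re Z'(T'')\le C_\delta\Im Z(T'')+\ell'(T^{(0,\delta]}),
$$
and the last term tends to zero with $\delta$. Finally, if $T\in\PP(\phi+\frac1{10},1]$, then $\lambda>0$ on its nonzero quotients. If $T\in\PP(0,\phi-\frac1{10}]$, then $\lambda\le0$ on its subobjects. This bounds the distance.
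\end{proof}

A \emph{move} is an application of Proposition \ref{deform}, or of its rotation that changes the imaginary part. A \emph{system} is a collection of stability conditions, one for each scale, obtained from $\sigma_0$ by the same finite sequence of moves. Let $\RR^{(D)}$ be the category for the scale $(N_i/D)$.

\begin{Lem}\label{rho}
For any system, $\rho_D:\RR\to\RR^{(D)}$ and $\rho_D^*$ preserve all the subcategories $\PP(I)$.
\end{Lem}

\begin{proof}
The functor $\rho_D\rho_D^*$ is the tensor product with the permutation representation on $\Gamma/\Gamma_D$. Let $\Theta$ be the tensor product with the regular representation of the finite group, of order $e$, which acts faithfully on this set. Then $\Theta$ contains $\rho_D\rho_D^*$ as a summand, and it is a summand of a sum of powers of $\rho_D\rho_D^*$. It is self-adjoint, and $\Theta^2\cong\Theta^{\oplus e}$. All these functors multiply $v$ by positive constants, as one sees on cells.

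Suppose that the lemma holds before a move. Then the functors are exact on the heart, and we must show that they preserve the new torsion pairs. Let $T$ be torsion-free, and let $X$ be the torsion part of $\Theta T$. The subobject $\Theta X\subset(\Theta T)^{\oplus e}$ has the class of $X^{\oplus e}$, so it is the torsion part. Hence $\Hom(X,\Theta T)=\Hom(\Theta X,T)=0$, and $X=0$. By adjunction $\Theta$ preserves torsion objects too. Since $\rho_D$ is exact and faithful, it reflects both classes. So $\rho_D^*$ preserves them, and by adjunction so does $\rho_D$.
\end{proof}

\subsection{The generic fibre}
Let $\K=\Bbbk((q))$. A \emph{model} is an object of the bounded derived category of $B\times X_1$ over $\Bbbk[[q]]$.

\begin{Prop}\label{generic}
An admissible $\sigma$ induces a numerical stability condition $\sigma_\K$ on $(B\times A)_\K$ with the same central charge. The assignment does not increase the distance between slicings. If the generic fibre of a model $G$ is semistable of phase $\phi$, and $\delta>0$, then the mass of $\iota(G/q^r)$ outside $(\phi-\delta,\phi+\delta)$ is bounded as $r\to\infty$.
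\end{Prop}

\begin{proof}
The t-structures extend to $\mathrm{Ind}\,\RR$. The functor $\iota$ extends to $\mathrm{Ind}\,\TT_1^\Bbbk$, the category of quasi-coherent torsion complexes, and has a right adjoint $\Psi$ that preserves colimits. Write $\approx$ for isomorphism after inverting $q$ in Hom groups. If a fixed power of $q$ kills the groups $H^*(F\otimes\OO(-a))$, then a power of $q$ kills $F$, by Beilinson's resolution and regularity. So (R2) shows that $F\approx\Psi\iota F$. Put $G/q^\infty=\operatorname{colim}G/q^r$. By formal GAGA, the functor $G_\K\mapsto\iota(G/q^\infty)$ is fully faithful after inverting $q$.

We claim that its image is closed under truncation. Let $X_r=\iota(G/q^r)^{>\phi}$, with colimit $X$. By Lemma \ref{six}, $\Per(X_r)$ is bounded. By (R3) with $N=1$, we have $X\approx\iota\Psi X$, and each module $q^CH^*(\Psi X\otimes\OO(-a))$ is a union of finite-length modules with boundedly many generators. So it is artinian. The $q$-adic completion of $\Psi X$ therefore has finitely generated cohomology up to bounded torsion, and its generic fibre is perfect. For a model $G'[1]$ of this generic fibre we get $\Psi X\approx G'/q^\infty$. This proves the claim, and gives bounded t-structures on $(B\times A)_\K$.

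Let $G_\K\in\PP(a,b]$, with $b-a\le\frac12$. Then $\iota(G/q^\infty)\approx U$, where $U$ is the colimit of the objects $U_s=\iota(G/q^s)^{(a,b]}$. The fibre of $q^r$ on $U$ is $c$-interleaved with $\iota(G/q^r)$, with $c$ independent of $r$. So, in the heart $\PP(a,a+1]$, the map $q^{2c}$ on $U/q^rU$ factors through a compact object, and hence through some $U_s/q^rU_s$. Taking $r=2c+1$ and multiplying by $q^s$, we get $q^{s+2c}U=q^{s+2c+1}U$.

It follows that $\iota(G/q^r)$ is interleaved with $\ker(q^r|U)\in\mathrm{Ind}\,\PP(a,b]$, uniformly in $r$. Its truncations outside $(a,b]$ are thus killed by a fixed power of $q$. They have bounded $\Per$, so they have bounded mass.

Since $v(\iota(G/q^r))=r[G_\K]$, the number $Z(G_\K)$ has phase in $[a,b]$, and $\|[G_\K]\|\le C|Z(G_\K)|$. By (R1) and (R2), $|Z(G_\K)|$ is bounded below if $G_\K\ne0$. So an object has boundedly many nonzero truncations for all partitions of $\R$. The categories $\bigcap_\delta\PP(\phi-\delta,\phi+\delta]$ therefore form a slicing with the support property.
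\end{proof}

Base change of stability conditions preserves distances and the support property \cite[Theorem 14.17]{BLM}. So it identifies the spaces $\Stab^\dagger(B)$ over all algebraically closed extensions of $k$. The field $\overline\K$ has the cardinality of $\C$. We fix an isomorphism $\overline\K\cong\C$ over $k$ that sends the $j$-invariant of the Tate curve to $j(E)$. Then $\sigma_\K$ gives a point of $\Stab(B\times E^n)$.

\begin{Lem}\label{start}
The family $\res(\sigma_{0,\K})$ lies in $\Lin^\dagger(B)$. For any system, $\res(\sigma_\K)$ is independent of the scale, and it is obtained from $\res(\sigma_{0,\K})$ by continuation along the moves.
\end{Lem}

\begin{proof}
Let $\EE$ be $\sigma_B$-semistable over a finite extension of $\K$. By semistable reduction, a multiple of its pushforward to $\K$ has a model with semistable special fibre. The closure of the origin in $\XX_N$ comes from a disjoint union of sections of $X_N$, and its structure sheaf is $2$-interleaved with the pullback from level $1$. By Proposition \ref{initial} and openness, its product with the model is semistable modulo $q^r$, at almost all levels $N_i$. So $\EE\boxtimes\OO_0$ is $\sigma_{0,\K}$-semistable of the same phase. Thus $\res(\sigma_{0,\K})$ takes the value $\sigma_B$, and is determined by this value and its central charge. Each move can be made along a straight segment, with slicings varying continuously. This gives the second assertion.
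\end{proof}


\section{The support estimate}\label{S4}

Throughout this section we fix a system $\sigma$ and put $\varsigma=\res(\sigma_\K)$. Constants called $C$ may depend on $\sigma$. We shall prove that $\|v\|\le3\kappa(\varsigma)\,m$.

\subsection{Quadratic tests}
Let $Q$ be rational and let $e$ be sufficiently divisible. The functions $u=Q/2+p\cdot x+s$, with $p\in e^{-1}\Z^n$ and $s\in e^{-2}\Z$, form finitely many $\Gamma$-orbits. For a function $h$ on $\DD_B$, put
$$
\langle h\rangle_{Q,e}(T)=e^{-n-2}\sum_{u\bmod\Gamma}h(W_uT).
$$
If $T\in\TT_N$ is induced from $P\in\TT_c$, this is a Riemann sum. As $e\to\infty$ it tends to $N^{-n-2}\bb^h(P,Q)$, where
$$
\bb^h(P,Q)=\int_{\R^{n+1}}h\big(W^c_{Q/2+p\cdot x+s}P\big)\,dp\,ds .
$$
By \eqref{max}, $\langle|\cdot|\rangle_{Q,e}\le CM$ on $\TT_N$ when $e\ge N$. For $Q=Q_j$, $e=N$ and $h(W)=[W]$, Mackey's formula shows that the average is $\int_Av(T)e^{Q_j}$.

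\begin{Lem}\label{visc}
Let $T\in\PP(a,b]$, and let $G\in\TT^\Bbbk_N$ be an approximant. Let $h(W)=g_W(\theta)$, computed for $\varsigma_{-Q}$, where $\theta\ge b$ or $\theta\le a-n-1$. Then $\langle h\rangle_{Q,e}(G)\le CM(G/t)$ for all sufficiently divisible $e$.
\end{Lem}

\begin{proof}
Let $\EE$ be $\varsigma_{-Q}$-semistable of phase $\phi$ over $\Bbbk$. We first show that, for $u$ as above and every $r$,
\begin{equation}\label{exact}
(\EE\boxtimes L_u^\vee)/q^r\in\RR\ \text{ has its measure concentrated at }\phi .
\end{equation}
Put $F=\EE\boxtimes L_{Q/2}^\vee$, and let $\gamma(X)$ be the integral of $g_X$ outside $[\phi-1,\phi]$. This function is subadditive, and it dominates the mass outside any neighbourhood of $\phi$, up to a constant.

Let $D$ run through the factorials, along an ultrafilter. The integers $N_i/D$, indexed by pairs $(D,i)$, form a scale. By (R3), its limit category is a full subcategory of the ultraproduct of the $\RR^{(D)}$. Taking ultraproducts of all the stability conditions in our sequence of moves gives admissible stability conditions on it, to which Proposition \ref{generic} and the proof of Lemma \ref{start} apply. Hence $\lim_D\gamma(F/q^s)=o(s)$, where $F/q^s$ is regarded in $\RR^{(D)}$. By subadditivity, $\lim_DD^{-2}\gamma(F/q^{rD^2})=0$.

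By (R1), the truncations of $F/q^{rD^2}$ away from $\phi$ are killed by $q^{o(D^2)}$. By Lemma \ref{rho}, those of $\rho_D^*(F/q^{rD^2})$ are killed by $q^{o(1)}$. Once $e$ divides $D$, Mackey's formula shows that this object contains $(\EE\boxtimes L_u^\vee)/q^r$ as a summand. An object of $\RR$ that is killed by every $q^\epsilon$ is zero. This proves \eqref{exact}.

If $\EE$ has phases greater than $b$, there are therefore no maps from $(\EE\boxtimes L_u^\vee)/q^r$ to any twist of $T$. Take $r$ large. By \eqref{Lu} and (R2), $t^C$ acts by zero on $\Hom(\EE,W_uG)$, with $C$ independent of $\EE$ and $u$. Taking $\EE=(W_uG)^{>b}$, we see that $t^C$ kills this truncation. Serre duality on $\XX_N$ identifies $\Hom(W_uG[n],\EE)$ with $\Hom(G,\EE\boxtimes L_u^\vee[1])$, up to a twist. So the same argument shows that $t^C$ kills $(W_uG)^{\le a-n}$. Hence $h(W_uG)\le h(W_u(G/t^C))$, and we average over $u$.
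\end{proof}

\subsection{Profiles}
A \emph{thin sequence} consists of objects $K_\nu\in\RR$ of bounded amplitude and bounded $\Per$, where $K_\nu$ is killed by $q^{\epsilon_\nu}$ and $\epsilon_\nu\to0$. Limits in $\nu$ are taken along an ultrafilter.

A \emph{gauge} is a function on $\DD_B$ of the form $\dim\Hom(\EE,W[i])$, or of the form $g_W(\theta)$ for a member of $\varsigma$. We also allow positive sums and integrals of these. We only use finitely many $\EE$, a compact set of members of $\varsigma$, and a large bounded range of $i$ and $\theta$, all fixed in advance. Gauges are additive on sums, subadditive in triangles, and bounded by $C|\cdot|$. Put $h[1](W)=h(W[1])$.

For a $1$-jet $y$ at $x\in\R^n/\Z^n$, let $\FF_y$ be the affine space of those $f\in\FF$ with $j^1_xf=y$. Let $\lambda_y$ be its Lebesgue measure, normalized by $df=\int\lambda_{(x,p,s)}\,dp\,ds$.

\begin{Lem}\label{profile}
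For a thin sequence there are a finite measure $\mu$ on $\Gamma\backslash J^1\R^n$ and, for each gauge $h$, a function $\bb^h(y,Q)\ge0$, linear and monotone in $h$ and continuous in $Q$, with the following properties.
\begin{enumerate}
\item For suitable approximants $G_\nu$ of levels $N_\nu$, with $\epsilon_\nu N_\nu^2\to\infty$, and for rational $Q$,
$$
\int\bb^h(y,Q)\,d\mu=\lim_\nu\lim_e\epsilon_\nu^{-1}\langle h\rangle_{Q,e}(G_\nu).
$$
\item With $\mu$ lifted to $J^1(\R^n/\Z^n)$, we have weak convergence of measures on $\FF$:
$$
\epsilon_\nu^{-1}h(W_fK_\nu)\,df\longrightarrow\int\bb^h\big(y,D^2f(x)\big)\,\lambda_y(df)\,d\mu(y).
$$
\item Let $\ell$ be a root and $\delta>0$. The values $\bb_-,\bb_0,\bb_+$ at $Q-\delta\ell^2$, $Q$, $Q+\delta\ell^2$ satisfy
$$
2\bb_0^h\le\bb_-^h+\bb_+^h,\qquad
\bb_+^h\le2\bb_0^h+\bb_-^{h[1]},\qquad
\bb_-^{h[1]}\le\bb_+^h+2\bb_0^{h[1]} .
$$
\end{enumerate}
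\end{Lem}

\begin{proof}
We drop the index $\nu$. Choose $N$ such that $l=\epsilon N^2$ is of order $N^{1/6}$. An approximant $G$ is killed by $t^{2l}$, so $G/t^{2l}\cong G\oplus G[1]$. Taking cones of maps between shifts of this object, we obtain $G'=G\oplus G[2j+1]$ for any fixed $j$. All the $W_uG$ lie in a fixed range of degrees. We take $j$ so large that our gauges vanish on the second summand. By \eqref{cells}, $G'$ has a filtration of length $O(l)$ by sums of cells, of total weight $O(lN^n)$.

We now cut $G'$ into small pieces. Take a maximal $l^2$-separated set of positions. Around each of its points choose a sphere, of radius between $l^2$ and $2l^2$. The balls have bounded overlap. So, by the pigeonhole principle, we can choose the radii such that the cells within distance $Cl$ of the spheres have total weight $O(N^n)$.

At step $i$ of the filtration, keep only the cells at distance more than $c_0(i+1)$ from the spheres. They have no maps to cells discarded earlier, so their attaching maps lift. By induction we get a map $P\to G'$, where $P$ is built from the kept cells and the cone from the discarded ones. Kept cells on different sides of a sphere have no maps between them. So $P=\bigoplus P_i$, where $P_i$ is built from cells in a ball of radius $2l^2$. Since $l^2=o(N)$, each $P_i$ is induced from an object of $\TT_c$, which we also call $P_i$.

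Let $w_i$ be the weight of $P_i$, and let $\pi_i=N^{n+2}M(P_i/t)$. Then
$$
\sum w_i=O(lN^n),\qquad\sum\pi_i=O(N^n).
$$
Let $y_i\in\Gamma\backslash J^1\R^n$ be the position of $P_i$, rescaled by the dilation. Define
$$
\mu=\lim\frac1{lN^n}\sum w_i\,\delta_{y_i},\qquad
\bb^h(\cdot,Q)\,\mu=\lim\frac1{lN^n}\sum\bb^h(P_i,Q)\,\delta_{y_i}.
$$
The discarded cells do not contribute in the limit, which gives (1).

By \eqref{inter}, changing the test functions by at most $c$, while keeping their second differences bounded, changes $\bb^h(P_i,Q)$ by $O((c+1)\pi_i)$. Such errors also vanish in the limit.

The function $\varphi(a)=\max_{b\in\Z}(ab-\lceil b^2/2\delta\rceil)$ on $\Z$ is convex and integer-valued. It differs from $\delta a^2/2$ by $O(1+1/\delta)$. The bundle $\OO(\varphi\circ\ell)$ is pulled back from a nef bundle on a thickened chain of rational curves. So it is generated by two non-equivariant sections near the support of $P_i$, and we get an exact sequence
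$$
0\to\OO(-\varphi\circ\ell)\to\OO^{\oplus2}\to\OO(\varphi\circ\ell)\to0 .
$$
The integral defining $\bb^h(P_i,Q)$ includes a sum over all characters of $\mathbb T$, so we may use this sequence. It gives (3) for $P_i$, with an error $O((1+1/\delta)\pi_i)$.

The squares of the roots form a basis of the quadratic forms. Iterating the first inequality therefore gives, on compact sets,
$$
|\bb^h(P_i,Q)-\bb^h(P_i,Q')|\le C\delta w_i+C\delta^{-2}\pi_i\qquad\text{if }|Q-Q'|\le\delta .
$$
So the densities can be chosen continuous in $Q$, and (3) holds.

For (2), we may replace $K$ by $G$, using \eqref{inter}, \eqref{Lu} and Lemma \ref{tomo}(1), and then by $P$. The piece $P_i$ contributes only when the $1$-jet of $f$ is within $o(1)$ of a lift of $y_i$. On the support of $P_i$, the function $f_N$ differs from its quadratic Taylor polynomial by $O(l^6/N)=O(1)$. Integrating first over the $1$-jet of $f$ gives $N^{-n-2}\bb^h(P_i,D^2f)$, up to a negligible error. Since $\epsilon N^{n+2}=lN^n$, this proves (2).
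\end{proof}

\subsection{Tangent planes}
Let $T=(T_i)\in\RR$ satisfy $\Per(T)<\infty$. For $f\in\FF$, the spaces $\bigoplus_aH^*(W_{f+s}(T_i)\otimes H^{-a})$, $s\in\R$, form a periodic persistence module. By the stability theorem \cite{CCG}, its barcode is $1$-Lipschitz in $f$ for the supremum norm. Lemma \ref{tomo}(1), applied to $T/q^\epsilon$, gives
$$
\lim_i\int\sum_{\text{bars}}\min(\epsilon,\text{length})\,df\le C\epsilon ,
$$
locally in $f$, with bars counted modulo the period.

Together with the Lipschitz property, this bounds the lengths of the bars, and the number of bars longer than a given $\epsilon$, locally uniformly. So the barcodes converge in $i$. The number of bars of the limit is locally integrable in $f$. Let $e_T$ be the measure on $\FF$ obtained by putting a unit mass at $f+s$ for each endpoint $s$, and integrating over $\FF/\R$. Then
\begin{equation}\label{end}
\epsilon^{-1}|W_f(T/q^\epsilon)|\,df\longrightarrow e_T\qquad(\epsilon\to0).
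\end{equation}
The left side is at most the average of the translates of $e_T$ by constants in $[0,\epsilon]$.

Let $\mu$ and $\bb(y,Q)$ be given by Lemma \ref{profile} for the thin sequence $T/q^{\epsilon_\nu}$ and the gauge $|\cdot|$, taken in the fixed range of degrees.

\begin{Lem}\label{rect}
For $\mu$-almost every $y$ there are a subspace $V\subset\R^n$, a quadratic form $Q_y$ on $V$, and a constant $C_y$, such that
$$
\bb(y,Q)\le C_y\,|\det(Q|_V-Q_y)|\qquad\text{for all }Q .
$$
\end{Lem}

\begin{proof}
Near a given bar of a given barcode, the nearby bars form a set of constant cardinality, and their sorted endpoints are $1$-Lipschitz. So $e_T$ is carried by countably many hypersurfaces $\{w=0\}$, where $w$ is defined on an open subset of $\FF$ and
\begin{equation}\label{mono}
\min(f'-f)\le w(f')-w(f)\le\max(f'-f).
\end{equation}
On each of them, $e_T$ has an integer-valued density with respect to $\delta(w)\,df$.

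Consider the measure $\beta=\bb(y,D^2f)\,\lambda_y(df)\,d\mu(y)$ on pairs $(y,f)$. By Lemma \ref{profile}(2) and \eqref{end}, it projects to $e_T$. So for $\beta$-almost every pair, $f$ is a $\lambda_y$-density point of some $\{w=0\}\cap\FF_y$.

Let $x$ be the base point of $y$. Among the $g\in\FF$ with $j^1_xg=0$, those that are positive away from $x$ and have $D^2g(x)>0$ form a nonempty open cone. By density, this cone contains a small $g$ with $w(f\pm g)=0$. For small $\psi\in\FF$, \eqref{mono} gives
$$
\min(\psi+g)\le w(f+\psi)\le\max(\psi-g).
$$
Both bounds are $\psi(x)+O(\|\psi\|^2)$. Thus $dw(f)$ is evaluation at $x$. Two of the functions $w$ have the same differential almost everywhere on their common zero set. So $f$ determines $y=y(f)$, and $\beta$ is the image of $e_T$ under $f\mapsto(y(f),f)$.

Split the hypersurfaces into countably many sets on which the quadratic estimate is uniform. On each of them, $w$ agrees to first order with a $C^{1,1}$ function, by Whitney's extension theorem. So $y(f)$ is Lipschitz there, and the approximate derivative of $dw$ is symmetric almost everywhere.

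Almost every fibre of $y$ has positive measure in $\FF_y$, which has codimension $n+1$. Hence almost every fibre meets one of countably many randomly chosen affine $(n+1)$-planes parallel to the constants. These planes cut the hypersurfaces in $n$-dimensional Lipschitz graphs. So, up to a null set, $y$ takes values in a countably $n$-rectifiable set $\Lambda$.

Write $Q=D^2f(x)$. Differentiating $p=df(x)$ in a direction $\psi$ gives
$$
\dot p-Q\dot x=d\psi(x).
$$
The right side is arbitrary, so $dp-Q\,dx$ is an isomorphism on $T_y\Lambda$. The symmetry of the second derivative of $w$ says that the projection of $T_y\Lambda$ to the $(x,p)$-space is Lagrangian. A Lagrangian plane is given by a subspace $V$ and a form $Q_y$ on $V$, and on it $\bigwedge(dp-Q\,dx)$ is proportional to
$$
J(Q)=\det(Q|_V-Q_y).
$$

By the coarea formula \cite[3.2.22]{Fed}, $\beta$ is an integer-valued function times $c(y)\,|J(D^2f)|\,\lambda_y\,d\mathcal H^n(y)$, with $c(y)>0$. So for almost every $y$, the ratio $\bb(y,Q)/|J(Q)|$ lies in a discrete subgroup of $\R$ for almost every $Q$. This ratio is continuous where $J\ne0$. It is therefore constant on each of the finitely many components of that set.
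\end{proof}

\subsection{Proof of the main theorem}

\begin{Prop}\label{key}
We have $\|v(T)\|\le3\kappa(\varsigma)\,m(T)$ for all $T\in\RR$.
\end{Prop}

\begin{proof}
After truncating and rotating, we may assume that $T\in\PP(\frac14,\frac34]$. The set
$$
\mathcal C=\{v:\|v\|\le3\kappa(\varsigma)\,\Re(e^{-5\pi\ii/8}Z(v))\}
$$
is a closed convex cone. We show that it contains $v(T)$.

\emph{Slices.} Let $T_s\subset T$ be the image of $q^s$ in $\PP(0,1]$. The function $\Im Z(T/T_s)$ is concave in $s$. By Lemma \ref{six}, $\Per(T_s)$ is locally bounded and $v(T_s)$ is locally Lipschitz for $s>0$. Also $v(T_s)\to v(T)$ as $s\to0$, and $T_s=0$ for large $s$. So it suffices to prove that $-\frac{d}{ds}v(T_s)\in\mathcal C$ for almost every $s$.

The map $s\mapsto e_{T_s}$ is lower semicontinuous on nonnegative test functions. It is thus measurable, and approximately continuous almost everywhere. Fix such a point $s$ at which the derivative exists, and choose $\epsilon_\nu\downarrow0$ with $e_{T_{s+\epsilon_\nu}}\to e_{T_s}$. The objects
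$$
K_\nu=T_s/T_{s+\epsilon_\nu}\in\PP(\tfrac14,1]
$$
form a thin sequence. Let $\bb^h$ be its profiles, with respect to a measure $\mu$ that also serves for $T_s/q^{\epsilon_\nu}$.

Since $K_\nu$ is a summand of $K_\nu/q^{\epsilon_\nu}$, we have
$$
|W_fK_\nu|\le|W_f(T_s/q^{\epsilon_\nu})|+|W_f(T_{s+\epsilon_\nu}/q^{\epsilon_\nu})|.
$$
So the limit measure in Lemma \ref{profile}(2) is at most $Ce_{T_s}$. The argument that $f$ determines $y$, in the proof of Lemma \ref{rect}, applies to $\bb^h$ as well, with the same map $y(f)$. Hence $\bb^h\le C\bb$, and for almost every $y$,
\begin{equation}\label{crofton}
\bb^h(y,Q)\le C_y|J(Q)| .
\end{equation}

\emph{Independence of the test.} Fix such a $y$. The polynomial $J$ is affine on each line $Q+\tau\ell^2$, for a root $\ell$, and $\bb^h$ is convex there. If $J$ is constant on the line, then $\bb^h$ is bounded, hence constant. Otherwise put the zero of $J$ at $\tau=0$. All profiles vanish there, by \eqref{crofton}. Lemma \ref{profile}(3) then gives, for $\tau>0$,
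$$
\bb^h(2\tau)=2\bb^h(\tau),\qquad\bb^h(\tau)=\bb^{h[1]}(-\tau).
$$
So $\bb^h$ is linear on each half-line. Let $i(Q)$ be the negative index of $Q|_V-Q_y$. Any two points where $J\ne0$ are joined by a chain of such lines. We conclude that
$$
E^h(y)=\bb^{h[i(Q)]}(y,Q)/|J(Q)|
$$
does not depend on $Q$.

The alternating sums of the gauges $\dim\Hom(\EE,W[i])$, for a basis $\EE$ of $\NN(B)$, are coordinates of $[W]$. Applying $E^h(y)$ to them defines $\vartheta(y)\in\NN(B)_\R$. The profile of the class $[W]$ is then $J(Q)\vartheta(y)$.

\emph{Phases.} Let $r=\dim V$. On $V\oplus V^\perp$ put
$$
Q^+=(Q_y+\delta)\oplus(-\delta^{-1}),\qquad Q^-=(Q_y-\delta)\oplus\delta^{-1}.
$$
Then $i(Q^+)=0$ and $i(Q^-)=r$. As $\delta\to0$, the point $\delta^{n-r}e^{-Q^+}$ converges in $\widetilde\LL$ to a real class $\xi=\xi(y)$ with $\int_A\xi e^Q=J(Q)$. The point $\delta^{n-r}e^{-Q^-}$ converges to $\xi[r-n]$.

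Apply Lemma \ref{visc} and Lemma \ref{profile}(1) to rational forms near $Q^\pm$. For almost every $y$, the profile at $Q^+$ has no mass in phases greater than $1$. The profile at $Q^-$ has no mass in phases less than $\frac14-n$. In the second case, the shift by $r$ and the passage from $\xi[r-n]$ to $\xi$ together raise phases by $n$. Let $\delta\to0$, using the continuity of $\varsigma$. We find that $E^h(y)=0$ when $h(W)$ is the integral of $g_W$, computed for $\varsigma_\xi$, outside a neighbourhood of $[-\frac34,1]$.

This gauge dominates the mass of $W$ outside a slightly larger neighbourhood of $[\frac14,1]$. Since $\cos(3\pi/8)>\frac13$, every $\varsigma_\xi$-semistable $\EE$ with phase near $[\frac14,1]$ has $[\EE]\otimes\xi\in\mathcal C$. Therefore
$$
\mathrm{dist}([W]\otimes\xi,\mathcal C)\le Ch(W)
$$
for all $W$, where classes and gauges are taken in the fixed range of degrees. The distance to $\mathcal C$ is sublinear, so this inequality passes to integrals and limits. Thus $\vartheta(y)\otimes\xi(y)\in\mathcal C$.

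\emph{Conclusion.} The number $\int_Av(K_\nu)e^{Q_j}$ is an average of classes $[W_uK_\nu]$. By \eqref{inter} and \eqref{Lu}, replacing $K_\nu$ by $G_\nu$ changes it by $O(N_\nu^{-2})=o(\epsilon_\nu)$. Lemma \ref{profile}(1) now gives
$$
-\frac d{ds}v(T_s)=\lim_\nu\frac{v(K_\nu)}{\epsilon_\nu}=\int\vartheta(y)\otimes\xi(y)\,d\mu(y)\in\mathcal C .
$$
\end{proof}

\begin{Thm}\label{main}
The image of the open embedding $\res$ contains $\Lin^\dagger(B)$. Hence $\Stab^\dagger(B\times E^n):=\res^{-1}(\Lin^\dagger(B))$ is a connected component, isomorphic to $\Lin^\dagger(B)$. It is the whole of $\Stab(B\times E^n)$ if $\Stab(B)$ is connected.
\end{Thm}

\begin{proof}
Join $\res(\sigma_{0,\K})$ to a given point of $\Lin^\dagger(B)$ by a path. On a neighbourhood of the path, $\kappa$ is at most some $\kappa_0$. Replace the path by a polygonal one in this neighbourhood, each of whose steps changes only the real or only the imaginary part of $Z$, by at most $1/(30\kappa_0)$ in operator norm.

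Suppose that we have a system at some vertex. By Lemma \ref{start} and Proposition \ref{key}, the next step satisfies $|Z'-Z|\le m/10$ on every scale. So Proposition \ref{deform} gives a system at the next vertex. At the last vertex, Proposition \ref{generic} gives the required stability condition. The remaining assertions hold because $\Lin^\dagger(B)$ is a connected component of $\Lin(B)$.
\end{proof}

Dividing by $\C$ gives Theorem \ref{A}. To obtain products, let $\sigma\in\Stab^\dagger(B)$ and $\tau\in\Stab(E^n)$. The family $\res(\tau)$ is a map $\widetilde\LL\to\Stab(\mathrm{pt})=\C$. Letting its values act on $\sigma$ gives a linear family on $B$, and hence a stability condition $\sigma\boxtimes\tau$ with central charge $Z_\sigma\otimes Z_\tau$.


\section{Weil--Petersson geometry}\label{S5}

Let $A=E_1^{n_1}\times\dots\times E_r^{n_r}$, with algebraically independent $j(E_i)$, and let $\Sp=\prod\Sp(2n_i,\Z)$. Let $U\subset\mathbb P\,\Hom(\NN(A),\C)$ be the set of $[Z]$ such that $Z(\xi_1\otimes\dots\otimes\xi_r)\ne0$ for all $[\xi_i]\in\overline{\HH}_{n_i}$.

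\begin{Thm}\label{products}
The central charge induces isomorphisms
$$
\Stab(A)/\C\cong U,\qquad\Aut(\DD_A)\backslash\Stab(A)/\C\cong\Sp\backslash U .
$$
\end{Thm}

\begin{proof}
We use induction on $r$, starting with a point. Let $B$ be the product of the first $r-1$ factors. By induction, $\Stab(B)$ is connected and $\Stab(B)/\C$ is the corresponding set $U_B$. By Theorem \ref{main}, $\Stab(A)$ is connected, and $\Stab(A)/\C$ is the set of $[Z]$ with $[Z(-\otimes\xi)]\in U_B$ for all $[\xi]\in\overline{\HH}_{n_r}$. This set is $U$. The curves are pairwise non-isogenous and have no complex multiplication. So, by \cite{Orl}, $\Aut(\DD_A)$ acts on the projective space through a surjection onto $\Sp$.
\end{proof}

Let $\mathfrak b$ be the bilinear form on central charges that is inverse to the Euler form. For a Calabi--Yau category of dimension $g$, the Weil--Petersson potential of \cite{FKY} is
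$$
K_{\mathrm{WP}}=-\log\big(\ii^{-g}\mathfrak b(Z,\overline Z)\big),
$$
wherever the argument is positive.

Write $Z=\chi(\mho,-)$. Let $\Stab^{\mathrm{red}}(A)$ be the locus where $\mho$ satisfies every homogeneous quadratic equation satisfied by the classes of all line bundles. For $A=E^2$ the only such equation is $\mathfrak b(Z,Z)=0$, so this is the locus considered in \cite{FKY}.

\begin{Cor}\label{WP}
There is an isomorphism
$$
\Aut(\DD_A)\backslash\Stab^{\mathrm{red}}(A)/\C\ \cong\ \prod\Sp(2n_i,\Z)\backslash\HH_{n_i},
$$
under which the Weil--Petersson metric is the product of the Bergman metrics.
\end{Cor}

\begin{proof}
A highest weight orbit is cut out by quadrics. So the equations define the cone over the product of the complex Lagrangian Grassmannians. As $Z$ does not vanish on the class of a point, we get
$$
Z(e^{\zeta_1}\otimes\dots\otimes e^{\zeta_r})=c\prod\det(\zeta_i-\omega_i)
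$$
for symmetric matrices $\omega_i$.

If $\Im\omega_i$ is not positive definite, the $i$-th factor vanishes at the point $\zeta_i$ with real part $\Re\omega_i$ whose imaginary part is the nonpositive part of $\Im\omega_i$. If $\Im\omega_i>0$, the graph of $\omega_i$ is a positive Lagrangian, so it is transverse to every seminegative one. Thus $[Z]\in U$ exactly when all $\omega_i\in\HH_{n_i}$. The group $\Sp$ acts on these Lagrangians in the standard way, which gives the isomorphism.

With $g=\dim A$ and $\omega=\sum\omega_i$, the computation of \cite[Section 4.1]{FKY} gives, for $|c|=1$,
$$
\ii^{-g}\mathfrak b(Z,\overline Z)=\frac{2^g}{g!}\int_A(\Im\omega)^g=\prod\det(2\Im\omega_i).
$$
So $K_{\mathrm{WP}}$ is the sum of the Bergman potentials $-\log\det(2\Im\omega_i)$, in the normalization of \cite{FKY}.
\end{proof}

\end{document}
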